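\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\na{\nabla}

\title[The one-phase Muskat problem in finite depth]{Global regularity and finite-time blow-up for the one-phase Muskat problem in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-phase Muskat problem over an impermeable bottom. In infinite depth, smooth graph interfaces are known to remain smooth graphs for all time. We prove that in three dimensions this holds in finite depth if and only if the bottom is flat. Over every other smooth periodic bottom, however gentle, there is an open set of smooth graphs, arbitrarily close to a state of rest in $W^{1,1}$, which turn over and then pinch off in finite time. Both the curvature and the fluid velocity become infinite. In two dimensions, by contrast, data of arbitrary size are global over every bottom of small curvature. In any dimension and over any bottom, they are global if the fluid is deep enough.
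\end{abstract}

\maketitle

\section{Introduction}

We consider an incompressible fluid that moves under gravity through a homogeneous porous medium, with a dry region above it and an impermeable layer below. Points are written $X=(x,y)\in\T^d\times\R$, where $\T=\R/2\pi\mathbb Z$, and $e$ is the upward unit vector. The fluid domain $\Omega_t$ lies between a free boundary $\Sigma_t$ and a fixed bottom
\[
\Gamma=\{y=b(x)\},\qquad b\in C^\infty(\T^d).
\]
With all physical constants set to one, the velocity $v$ and the pressure $p$ obey Darcy's law
\begin{equation}\label{Darcy}
v=-\na p-e,\qquad \na\cdot v=0\quad\text{in }\Omega_t,
\end{equation}
and the boundary conditions
\begin{equation}\label{bc}
p=0\ \text{ and }\ \cV=v\cdot N\quad\text{on }\Sigma_t,\qquad v\cdot\nu=0\quad\text{on }\Gamma .
\end{equation}
Here $N$ is the outward unit normal to $\Sigma_t$, $\cV$ is its normal velocity, and $\nu$ is the upward unit normal to $\Gamma$. This is the one-phase Muskat problem in finite depth, the basic free boundary model for the water table of an aquifer. We say that $\Sigma_t$ is a \emph{smooth graph} if $\Sigma_t=\{y=f(x,t)\}$ with $f(\cdot,t)$ smooth and $f>b$.

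The short-time theory is well developed \cite{ES,CCG11,CCG13,CGS,AMS} and allows for general bottoms \cite{NP}. For long times the known results depend on the model and on the geometry. With two fluids, a graph can turn over \cite{CCFGL} and then lose regularity \cite{CCFG13}. Rigid walls affect this scenario \cite{CGO}, and an interface touching a wall can become singular from small data \cite{Zlatos}. With one fluid, an interface that is \emph{not} a graph can intersect itself while its curvature stays bounded, which is called a splash \cite{CCFG16}.

One-phase \emph{graphs} have so far been the case without singularities. Dong, Gancedo and Nguyen \cite{DGN} asked whether they generate unique global solutions, and how regular these are. In infinite depth they constructed unique global solutions from Lipschitz graphs of any size, for $d=1$ in \cite{DGN} and for $d=2$ in \cite{DGN3}; see also \cite{STT}. Alazard and Koch \cite{AK} then proved that smooth graphs stay smooth in every dimension. Acute corners, on the other hand, may persist for some time \cite{APW,AK}. All these large-data results use the invariance of the problem under vertical translations, which turns the comparison principle into a bound on the slope. A bottom destroys this invariance. For results in finite depth near equilibrium we refer to \cite{Nguyen}, and for surface tension to \cite{DK}.

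In this paper we decide for which bottoms three-dimensional graphs remain regular.

\begin{theo}\label{theo:main}
Let $d=2$.
\begin{itemize}
\item[(i)] If $b$ is constant, every smooth graph generates a global classical solution, which remains a smooth graph.
\item[(ii)] If $b$ is not constant, let $m>\max b$ and $\eps>0$. There is a nonempty set of smooth initial graphs $f_0$, open in the $C^2$ topology and with $\|f_0-m\|_{W^{1,1}(\T^2)}<\eps$, for which the classical solution has lifespan $T^*<\eps$. The free boundary stays at a positive distance from the bottom. It turns over before $T^*$, that is, $N\cdot e<0$ at some point of some $\Sigma_t$. Finally,
\begin{equation}\label{blowup}
\lim_{t\uparrow T^*}\max_{\Sigma_t}|\mathrm{II}|=\infty,\qquad \lim_{t\uparrow T^*}\|v(t)\|_{L^\infty(\Omega_t)}=\infty,
\end{equation}
where $\mathrm{II}$ is the second fundamental form.
\end{itemize}
\end{theo}

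To our knowledge, these are the first finite-time singularities for the one-phase Muskat problem that start from smooth graphs. They are not splashes. We show that at every singular point the dry region collapses onto a line or a point, and never onto a plane.

The second theorem gives global regularity for data of arbitrary size. It contains part (i) above, and it shows that part (ii) has no two-dimensional analogue.

\begin{theo}\label{theo:global}
Let $d\ge1$. There are constants $H=H(d,\|D^2b\|_{L^\infty})$ and $c_0>0$, the second one absolute, with the following property. Let $f_0$ be a smooth graph, and assume one of the conditions
\begin{itemize}
\item[(a)] $b$ is constant;
\item[(b)] $\min f_0\ge\max b+H$;
\item[(c)] $d=1$ and $\|b''\|_{L^\infty}\le c_0$.
\end{itemize}
Then the classical solution is global. It is a smooth graph at all times, and it is real analytic in $x$ for $t>0$.
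\end{theo}

Some restriction on the bottom is needed in (c).

\begin{prop}\label{prop:2D}
For $d=1$ there are a smooth bottom and a smooth initial graph for which $T^*<\infty$.
\end{prop}

\begin{rema}
The singular data in Theorem \ref{theo:main} are steep and come close to the bottom. By Theorem \ref{theo:global}(b), some condition of the second kind is necessary. We do not determine the blow-up rate in \eqref{blowup}, nor the exact class of bottoms with global regularity when $d=1$.
\end{rema}

Both theorems depend on the sign of $\p_yp$, that is, on whether the fluid ever descends faster than in free fall. Integrating the pressure along free-fall trajectories gives, at each time, a solution of the obstacle problem. This transform goes back to Baiocchi and Torelli \cite{Torelli}; see also \cite{EJ}. Its use for the Muskat problem is due to Alazard and Koch \cite{AK}. If $\p_yp<0$, an argument of Alt \cite{Alt} and Caffarelli's regularity theory \cite{C77,C98} exclude singular points. Over a flat bottom the sign is automatic. In case (c) it follows from a new maximum principle for $\beta+\lambda p$, where $\beta$ is the inclination of the isobars.

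In three dimensions a line has zero capacity. A thin dry well that reaches almost to the bottom therefore leaves the pressure nearly unchanged, except very close to the well, where the fluid rushes in. On a sloping bottom part of this flow goes downhill faster than free fall, so that $\p_yp>0$ somewhere. We place a second, much thinner well there. Each of its cross-sections closes at a rate proportional to the ambient pressure, so an upper section closes before a lower one. The logarithmic law for slender dry regions is familiar from the formal and numerical study of contracting bubbles \cite{MKR,MDM}. A blow-up analysis then shows that no splash can occur first. The behavior of the speed at singular points of general Hele-Shaw flows has recently been studied in \cite{CKM}.

\section{The pressure and the Baiocchi transform}

\begin{nota}
We write $n=d+1$, $\cO=\{y>b(x)\}$, $N_y=N\cdot e$ and $\nu_y=\nu\cdot e$. The ball of radius $r$ centered at $X$ is $B_r(X)$, and $B_r=B_r(0)$. The hydraulic head is $\phi=p+y$.
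\end{nota}

\subsection{Classical solutions}

\begin{defi}
An \emph{admissible surface} is a smooth, compact, connected, embedded hypersurface $\Sigma\subset\cO$ that separates $\Gamma$ from $y=+\infty$. The region $\Omega$ between $\Gamma$ and $\Sigma$ is an \emph{admissible domain}. A \emph{classical solution} is a smooth family of admissible surfaces satisfying \eqref{Darcy}--\eqref{bc}.
\end{defi}

For an admissible domain, both $\Omega$ and $\cO\setminus\Omega$ are connected. For small $|\delta|$ we denote by $\Omega^\delta$ the admissible domain obtained by moving $\Sigma$ a distance $\delta$ along $N$. The pressure of $\Omega$ solves
\begin{equation}\label{pressure}
\Delta p=0\ \text{ in }\Omega,\qquad p=0\ \text{ on }\Sigma,\qquad \p_\nu p=-\nu_y\ \text{ on }\Gamma,
\end{equation}
and we extend it by zero to $\cO$. In weak form,
\begin{equation}\label{weak}
\int_\Omega\na p\cdot\na\psi\,dX=\int_{\T^d}\psi(x,b(x))\,dx
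\end{equation}
for all $\psi\in H^1(\Omega)$ vanishing on $\Sigma$.

The following facts are consequences of the maximum principle and Hopf's lemma. Since $\p_\nu p<0$ on $\Gamma$, we have $p>0$ in $\Omega\cup\Gamma$ and $\na p=-|\na p|N\neq0$ on $\Sigma$. Hence the extension of $p$ is subharmonic in $\cO$, and
\begin{equation}\label{velocity}
\cV=|\na p|-N_y,\qquad |\na p|>0\quad\text{on }\Sigma .
\end{equation}
Since $\p_\nu\phi=0$ on $\Gamma$, we have $\min_\Sigma y\le\phi\le\max_\Sigma y$ in $\Omega$. Finally, a larger domain has a larger pressure.

The inequality in \eqref{velocity} is the Rayleigh--Taylor condition. We take the resulting local theory as known.

\begin{prop}\label{prop:local}
Every admissible surface is the initial value of a unique classical solution, defined on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\Sigma_t$ does not converge in $C^\infty$ to an admissible surface as $t\uparrow T^*$.
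\end{prop}

For graphs over a general bottom see \cite{NP}. For general surfaces this is the theory of Escher and Simonett \cite{ES} for Hele-Shaw flow with a positive flux through a fixed boundary. Their argument is unchanged by the term $-N_y$ in \eqref{velocity}, which is a vertical translation.

\begin{lemm}\label{lemm:barriers}
Let $\Sigma_t$ be a classical solution.
\begin{itemize}
\item[(i)] $\max_{\Sigma_t}y$ is nonincreasing. As long as $\Sigma_t$ is a smooth graph, $\min f$ is nondecreasing.
\item[(ii)] There are $A,\delta_0>0$, depending only on $b$, such that
\[
\dist(\Sigma_t,\Gamma)\ge\min\{\delta_0,\dist(\Sigma_0,\Gamma)\}\,e^{-2At}.
\]
\item[(iii)] For each admissible domain $D$ there are $C,\delta_1>0$ such that $\Omega_0\subset D^\delta$ with $\delta\ge0$ implies $\Omega_t\subset D^{\delta+Ct}$, as long as $\delta+Ct\le\delta_1$.
\end{itemize}
\end{lemm}

\begin{proof}
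In each case it suffices to estimate $\cV$ at a point where the relevant extremum is attained.

(i) At a highest point of $\Sigma_t$ the head $\phi$ is maximal, so $\cV=-\p_N\phi\le0$. At a lowest point it is minimal, so $\cV\ge0$.

(ii) Let $\varrho$ be the distance to $\Gamma$, and extend $\nu_y$ as a constant along normals. Suppose that $\delta=\dist(\Sigma_t,\Gamma)\le\delta_0$. In the layer $\{\varrho<\delta\}$ set
\[
\underline p=\nu_y(\delta-\varrho)-A(\delta^2-\varrho^2).
\]
If $\delta_0$ is small and $A$ is large, then $\Delta\underline p\ge0$. Moreover $\underline p=0$ on $\{\varrho=\delta\}$ and $\p_\nu\underline p=-\nu_y$ on $\Gamma$. Hence $p\ge\underline p$. At a point of $\Sigma_t$ with $\varrho=\delta$ we have $N_y=\nu_y$ and $|\na p|\ge\nu_y-2A\delta$, so $\cV\ge-2A\delta$.

(iii) The pressures of the domains $D^\delta$, $0\le\delta\le\delta_1$, are uniformly Lipschitz. If $\Omega_t\subset D^\delta$ and their boundaries touch, then $|\na p|$, and hence $\cV$, is bounded at the touching point.
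\end{proof}

\subsection{The Baiocchi transform}
For a classical solution and $X\in\cO$ we set
\begin{equation}\label{def:u}
u(X,t)=\int_0^tp\big(X+(t-s)e,s\big)\,ds,\qquad D_t=(\Omega_0-te)\cap\cO .
\end{equation}
Thus $D_t$ is the initial fluid after falling freely for a time $t$. The pressure is bounded, by Lemma \ref{lemm:barriers}(i). Hence if $T^*<\infty$, then \eqref{def:u} also makes sense for $t=T^*$, and we define $\Omega_{T^*}=\{u(\cdot,T^*)>0\}$ and $\Sigma_{T^*}=\p\Omega_{T^*}\cap\cO$.

\begin{prop}\label{prop:Baiocchi}
For every finite $t\in(0,T^*]$ we have $\{u(\cdot,t)>0\}=\Omega_t$, $\overline{D_t}\cap\cO\subset\Omega_t$, and
\begin{equation}\label{eq:u}
\Delta u(\cdot,t)=\chi_{\Omega_t\setminus D_t}\quad\text{in }\cO .
\end{equation}
The map $t\mapsto u(\cdot,t)$ is continuous with values in $C^1_{\rm loc}(\cO)$.
\end{prop}

\begin{proof}
By \eqref{velocity}, the surfaces $\Sigma_t+te$ move outward with the positive speed $|\na p|$. This gives the first two assertions for $t<T^*$. Let $\chi(\cdot,t)$ be the indicator function of $\Omega_t$. In the sense of distributions in $\cO$, both $(\p_t-\p_y)\chi$ and $\Delta p$ equal $|\na p|$ times the surface measure of $\Sigma_t$. Integrating along the lines $s\mapsto(X+(t-s)e,s)$ gives \eqref{eq:u}.

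The function $u(X-te,t)$ is nondecreasing and Lipschitz in $t$, and its Laplacian is bounded. This yields the continuity. The case $t=T^*$ follows by monotone convergence.
\end{proof}

\section{Singular points}

By Proposition \ref{prop:Baiocchi} and Lemma \ref{lemm:barriers}(ii), for $t>0$ the function $u(\cdot,t)$ solves the obstacle problem
\begin{equation}\label{obstacle}
\Delta u=\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
in a neighborhood of $\Sigma_t$. We recall the basic theory of \eqref{obstacle}.

\begin{theo}[\cite{C77,C98,KN,PSU}]\label{theo:obstacle}
Let $u$ solve \eqref{obstacle} in an open subset of $\R^n$.
\begin{itemize}
\item[(i)] $u\in C^{1,1}_{\rm loc}$. If $X\in\overline{\{u>0\}}$ and $B_r(X)$ lies in the domain, then $\sup_{B_r(X)}u\ge r^2/(2n)$.
\item[(ii)] At a point $X\in\p\{u>0\}$, the functions $r^{-2}u(X+r\,\cdot)$ converge locally uniformly as $r\to0$. The limit is either a half-space solution, and $X$ is called \emph{regular}, or a quadratic form $q_X\ge0$ with $\Delta q_X=1$, and $X$ is called \emph{singular}. Near a regular point, $\p\{u>0\}$ is an analytic hypersurface with $\{u>0\}$ on one side.
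\item[(iii)] Let solutions $u_k$ converge locally uniformly to $u$. Their free boundary points accumulate only at free boundary points of $u$. Near a regular point of $u$, their free boundaries converge in $C^\infty$ to that of $u$. A limit of singular points of the $u_k$ is a singular point of $u$, and the quadratic forms converge.
\end{itemize}
\end{theo}

We refer to (i) as nondegeneracy. We will also use the following observation. If $\p_\xi u\ge0$ near a singular point $X$, then the linear function $\p_\xi q_X$ is nonnegative, hence zero. In particular,
\begin{equation}\label{cone}
\text{$u$ cannot be monotone in an open cone of directions near a singular point.}
\end{equation}

\begin{prop}[\textbf{Continuation}]\label{prop:cont}
If $T^*<\infty$, then $u(\cdot,T^*)$ has a singular point on $\Sigma_{T^*}$.
\end{prop}

\begin{proof}
Otherwise Theorem \ref{theo:obstacle}(iii) and Lemma \ref{lemm:barriers} show that $\Sigma_t$ converges in $C^\infty$ to the admissible surface $\Sigma_{T^*}$. This contradicts Proposition \ref{prop:local}.
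\end{proof}

The next lemma is Alt's argument for the dam problem \cite{Alt}.

\begin{lemm}\label{lemm:Alt}
Let $u$ solve \eqref{obstacle} near a free boundary point $X_0$, and assume that $\p_yu<0$ in $\{u>0\}$. Then $X_0$ is regular, and $N_y>0$ at $X_0$.
\end{lemm}

\begin{proof}
After translating and scaling, $X_0=0$ and the assumptions hold in $B_2$. For $|\xi|\le1$ let
\[
w=-A\,\p_yu+\p_\xi u-u .
\]
Since $u\ge0$ is $C^{1,1}$, we have $|\na u|\le C\sqrt u$ in $B_1$. So there is $\eta>0$ such that $w>-1/(8n)$ on $\overline{B_1}\cap\{u\le\eta\}$, for every $A\ge0$. On the compact set $\overline{B_1}\cap\{u\ge\eta\}$ we have $w\ge0$ if $A$ is large.

Suppose that $w(X_1)<0$ for some $X_1\in B_{1/2}$. The function $w+|X-X_1|^2/(2n)$ is harmonic in $B_{1/2}(X_1)\cap\{u>0\}$, nonnegative on the boundary of this set, and negative at $X_1$. This is impossible. Hence $w\ge0$ in $B_{1/2}$, and $u$ is nondecreasing in all directions $-Ae+\xi$. The lemma follows from \eqref{cone}.
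\end{proof}

We also need to know that a smooth boundary cannot produce a singular point before it has moved a definite distance. The proof is given in Appendix \ref{app:small}.

\begin{lemm}\label{lemm:small}
For every $M\ge1$ there is $\eps_1>0$ with the following property. Let $D\subset\R^3$ be open and satisfy the interior and exterior ball conditions with radius $1/M$ at each point of $\p D\cap B_1$. Let $u\ge0$ solve $\Delta u=\chi_{\{u>0\}\setminus D}$ in $B_1$. If $0\notin\overline D$ is a singular point, then $\sup_{B_1}u\ge\eps_1$.
\end{lemm}

\section{Vertical monotonicity and global regularity}

If $\Sigma$ is a smooth graph, then $\p_yp=-|\na p|N_y<0$ on $\Sigma$. By the maximum principle, $\p_yp<0$ on $\Gamma$ therefore implies $\p_yp<0$ in $\overline\Omega$. In this section we normalize $\max b=0$.

\subsection{Deep fluid}

\begin{lemm}\label{lemm:deep}
There is $H=H(d,\|D^2b\|_{L^\infty})$ such that $\p_yp\le-\frac12$ on $\Gamma$ for every smooth graph $f$ with $\min f\ge H$.
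\end{lemm}

\begin{proof}
Let $m=\min f$ and $K=\max_\Gamma|\p_y\phi|$. Since $\p_y\phi<1$ on $\Sigma$, the harmonic function $1+K-\p_y\phi$ is nonnegative in $\Omega$. By the divergence theorem, its mean over $\T^d\times\{y\}$ equals $1+K$ for $0<y<m$. Harnack's inequality gives
\[
|\p_y\phi|\le C(1+K)\quad\text{for }1\le y\le m-1 .
\]
Let $\omega(y)$ be the oscillation of $\phi$ on $\T^d\times\{y\}$. Since $\Delta_x\phi=-\p_y^2\phi$, interior estimates yield $\omega(m-2)\le C(1+K)$.

By the Neumann condition, $\omega(y)$ is also the oscillation of $\phi$ on the whole region below height $y$. So Harnack's inequality gives $\omega(y-1)\le\theta\omega(y)$ for $2\le y\le m-2$, with $\theta=\theta(d)<1$. The boundary gradient estimate for the Neumann problem now implies
\[
K\le C\omega(2)\le C\theta^H(1+K),
\]
where $C$ depends only on $d$ and $\|D^2b\|_{L^\infty}$. For large $H$ we obtain $K\le\frac12$. Finally, $\p_yp=\p_y\phi-1$.
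\end{proof}

\subsection{Gentle bottoms in two dimensions}

\begin{lemm}\label{lemm:gentle}
There is $c_0>0$ such that, if $d=1$ and $\|b''\|_{L^\infty}\le c_0$, then $\p_yp<0$ on $\Gamma$ for every smooth graph.
\end{lemm}

\begin{proof}
We take $c_0\le1$, and let $H$ be a constant for which Lemma \ref{lemm:deep} holds whenever $\|b''\|_{L^\infty}\le1$. It suffices to treat graphs with $\min f\le H$.

\textbf{Step 1: A bound for the pressure.} On every line $\T\times\{y\}$ with $y>H$, the pressure vanishes at some point. Hence $\|p\|_{L^2(\{H<y<H+1\})}\le C\|\na p\|_{L^2}$. Using \eqref{weak} and integrating along vertical segments, we get
\[
\|\na p\|_{L^2}^2=\int_\T p(x,b(x))\,dx\le C\|\na p\|_{L^2}.
\]
So $\|\na p\|_{L^2}\le C$. Since $p$ is subharmonic, it is bounded on $\{y=H+\frac12\}$. The maximum principle for $p+y$ below this line gives $p\le C_1$ on $\Gamma$, with an absolute constant $C_1$.

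\textbf{Step 2: An a priori estimate.} Assume that $\p_yp<0$ on $\Gamma$, and hence in $\overline\Omega$. Write
\[
\na p=-R(\sin\beta,\cos\beta),\qquad R>0,\quad|\beta|<\tfrac\pi2 .
\]
Since $-\p_xp+i\p_yp=-iRe^{i\beta}$, the function $\log R+i\beta$ is holomorphic. On $\Sigma$ we have $|\beta|\le\arctan\|f'\|_{L^\infty}$.

On $\Gamma$ let $s$ be arc length, $\theta=\arctan b'$ and $\kappa=\p_s\theta$. The boundary condition reads $R\cos(\beta+\theta)=\cos\theta$. With $\sigma=\tan(\beta+\theta)$, this and the Cauchy--Riemann equations give
\[
\p_sp=-\sigma\cos\theta,\qquad \p_\nu\beta=\p_s\log R=\sigma(\p_s\beta+\kappa)-\kappa\tan\theta .
\]
Let $\lambda=1/(10C_1)$, and choose $c_0$ so small that $|\theta|\le\frac1{10}$ and $|\kappa|<\lambda\cos\theta$.

Suppose that the harmonic function $\beta+\lambda p$ attains its maximum at a point of $\Gamma$. At that point $\p_s\beta=\lambda\sigma\cos\theta$, and
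\[
0\ge\p_\nu(\beta+\lambda p)=\lambda\cos\theta\,(\sigma^2-1)+\kappa(\sigma-\tan\theta).
\]
If $\sigma\ge2$, the right-hand side is at least $(\sigma+1)(\lambda\cos\theta-|\kappa|)>0$. So $\sigma<2$, and the maximum is at most $\arctan2+\frac15<\arctan4$.

The same argument applies after the reflection $x\mapsto-x$. Since $p\ge0$, we conclude that $|\tan\beta|\le L:=\max\{4,\|f'\|_{L^\infty}\}$ in $\overline\Omega$. As $R\ge\cos\theta\ge\frac12$ on $\Gamma$,
\begin{equation}\label{apriori}
\p_yp=-R\cos\beta\le-\frac1{2\sqrt{1+L^2}}\quad\text{on }\Gamma .
\end{equation}

\textbf{Step 3: Continuity.} Consider the graphs $f+a$ for $0\le a\le H-\min f$. The set of $a$ for which $\p_yp<0$ on $\Gamma$ is open. It is closed by \eqref{apriori}, and it contains the right endpoint by Lemma \ref{lemm:deep}. Hence it contains $a=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:global}}
Let $T\le T^*$ be the supremum of the times up to which $\Sigma_t$ is a smooth graph. For $t<T$ we have $\p_yp<0$ on $\Gamma$. In case (a) this is the boundary condition. In case (b) it follows from Lemmas \ref{lemm:barriers}(i) and \ref{lemm:deep}, and in case (c) from Lemma \ref{lemm:gentle}. So $\p_yp<0$ in $\Omega_t$.

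Suppose that $T<\infty$. By \eqref{def:u}, the function $(\p_yu)(X-te,t)$ is nonincreasing in $t<T$, and it is negative once $X-te\in\Omega_t$. Letting $t\uparrow T$ we find $\p_yu(\cdot,T)<0$ in $\Omega_T$. By Lemma \ref{lemm:Alt}, all points of $\Sigma_T$ are regular and $N_y>0$ on $\Sigma_T$. Proposition \ref{prop:cont} gives $T<T^*$, and $\Sigma_t$ remains a smooth graph beyond $T$. This is a contradiction.

Analyticity follows from Theorem \ref{theo:obstacle}(ii). \qed

\section{Thin wells in three dimensions}

From now on $d=2$. We first record that a thin well does not affect the pressure away from its axis.

\begin{lemm}\label{lemm:capacity}
Let $D$ be an admissible domain with pressure $P$, and let $\ell$ be a vertical line. Let $\Omega_k$ be admissible domains, with pressures $p_k$, such that
\[
D^{-\delta_k}\setminus\{\dist(\cdot,\ell)\le\delta_k\}\subset\Omega_k\subset D^{\delta_k},\qquad\delta_k\to0 .
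\]
Then $p_k\to P$ in $L^2(\cO)$, and uniformly on compact subsets of $(D\cup\Gamma)\setminus\ell$.
\end{lemm}

\begin{proof}
By \eqref{weak}, $p_k$ is bounded in $H^1(\cO)$. Any weak limit vanishes outside $D$, and satisfies \eqref{weak} for test functions with compact support in $(D\cup\Gamma)\setminus\ell$. A line has zero capacity in $\R^3$, so these are dense among the test functions for $D$. Hence the limit is $P$. The uniform convergence follows from elliptic estimates for $p_k-P$, which is harmonic with zero Neumann data on $\Gamma$.
\end{proof}

The next proposition is where we use that the bottom is not flat.

\begin{prop}\label{prop:inversion}
Assume that $b$ is not constant, and let $m>\max b$. There are smooth graphs $f_1$, with $\|f_1-m\|_{W^{1,1}}$ arbitrarily small, whose pressure satisfies $\p_yp>0$ at some point of $\Gamma$.
\end{prop}

\begin{proof}
Choose $x_0$ with $\na b(x_0)\ne0$, and let $\gamma$ solve $\gamma'=\na b(\gamma)$, $\gamma(0)=x_0$. Define $s_1>0$ by
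\[
s_1\big(1+\|\na b\|^2_{L^\infty}\big)=\tfrac12\big(m-b(x_0)\big),
\]
and set $x_1=\gamma(s_1)$. Then $x_1\ne x_0$, because $b$ increases strictly along $\gamma$.

Let $\zeta_r$ be a standard cutoff with values in $[0,1]$, equal to $1$ for $|x-x_0|\le r$ and to $0$ for $|x-x_0|\ge2r$. For small $\delta>0$ put
\[
f_1=m-\zeta_r\,(m-b-\delta).
\]
Then $b<f_1\le m$ and $\|f_1-m\|_{W^{1,1}}\le Cr$. Let $g(x)=\phi(x,b(x))$ be the head on the bottom.

The head of the flat graph $m$ is identically $m$. By Lemma \ref{lemm:capacity}, $g(x_1)\to m$ as $r\to0$, uniformly in $\delta$.

Next fix $r$ and let $X_0=(x_0,b(x_0))$. The pressure is a nonnegative subsolution in $\cO$ with bounded Neumann data. So for small $\eta<r$ the local maximum principle gives
\[
p(X_0)\le C\eta^{-3/2}\|p\|_{L^2(B_\eta(X_0)\cap\cO)}+C\eta .
\]
In this ball, $p$ is bounded and supported in a layer of thickness $\delta$. Hence $p(X_0)\to0$ as $\delta\to0$, that is, $g(x_0)\to b(x_0)$.

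Taking first $r$ and then $\delta$ small, we obtain
\begin{equation}\label{jump}
g(x_1)-g(x_0)>\tfrac12\big(m-b(x_0)\big).
\end{equation}
On $\Gamma$ we have $\p_y\phi=\na b\cdot\na_x\phi$, and therefore
\[
\frac d{ds}g(\gamma(s))=\na b\cdot(\na_x\phi+\p_y\phi\,\na b)=(1+|\na b|^2)\,\p_y\phi .
\]
If $\p_yp\le0$ on $\Gamma$, then $\p_y\phi\le1$, and integrating over $[0,s_1]$ contradicts \eqref{jump}.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

Part (i) is Theorem \ref{theo:global}(a). For part (ii), fix $f_1$ as in Proposition \ref{prop:inversion}, with $\|f_1-m\|_{W^{1,1}}<\eps/2$. Let $D$ be its domain and $P$ its pressure. By continuity there are $x_*\in\T^2$, heights $y_0<y_1<y_2$ and $\eta\in(0,y_1-y_0)$ such that the closed cylinder
\[
\{|x-x_*|\le\eta,\ y_0-\eta\le y\le y_2+\eta\}
\]
lies in $D$, and $\p_yP>0$ on it. We write
\[
Y_i=(x_*,y_i),\qquad X_*=(x_*,f_1(x_*)),\qquad \cN=\{|x-x_*|<\eta,\ y_1-\eta<y<y_2+\eta\}.
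\]
Constants below may depend on these choices, but not on the small parameter $\rho$.

\medskip
\textbf{Step 1: The initial data.} Let $W_\rho$ be the closed $\rho$-neighborhood of the ray $\{x_*\}\times[y_0,\infty)$. Let $\cU_\rho$ be the set of smooth graphs $f_0$ such that:
\begin{itemize}
\item[(W1)] the symmetric difference of $\Omega_0$ and $D\setminus W_\rho$ lies in the union of $B_{M\rho}(X_*)$ and the $\rho^2$-neighborhood of $\{y=f_1\}\cup\p W_\rho$;
\item[(W2)] $\Sigma_0$ satisfies the interior and exterior ball conditions with radius $\rho/M$.
\end{itemize}
To produce such a graph, start from $D\setminus W_\rho$, whose upper boundary has $N_y\ge0$. Round off the rim of the well at scale $\rho$, smooth the junction of its wall with its hemispherical floor, and taper the wall by an angle much smaller than $\rho^2$. The result is a smooth graph. It differs from $f_1$ only over a disk of radius $C\rho$, where its area is $O(\rho)$. So it is $O(\rho)$-close to $f_1$ in $W^{1,1}$. If $M$ is fixed large enough, independently of $\rho$, then a $C^2$-neighborhood of this graph lies in $\cU_\rho$.

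We prove that all the conclusions hold for every $f_0\in\cU_\rho$ when $\rho$ is small. The symbol $o(1)$ refers to $\rho\to0$, uniformly over $\cU_\rho$. We set
\[
\Lambda=\rho^2\log(1/\rho).
\]

\medskip
\textbf{Step 2: Short-time estimates.} Let $0<t\le\min\{\rho,T^*\}$. By (W1),
\begin{equation}\label{well}
\cN\cap\{|x-x_*|>\rho+\rho^2\}\subset D_t\cap\cN\subset\{|x-x_*|\ge\rho-\rho^2\}.
\end{equation}
By (W1), Proposition \ref{prop:Baiocchi} and Lemma \ref{lemm:barriers}(iii), for $s<t$ we have
\[
D^{-C\rho}\setminus\{|x-x_*|\le C\rho\}\subset\Omega_s\subset D^{C\rho}.
\]
Let $\mathsf d(X)=\dist(X,\{y\ge f_1\})$. Comparison with the pressure of $D^{C\rho}$ gives
\begin{equation}\label{upper}
u(X,t)\le Ct\,(\mathsf d(X)+\rho),
\end{equation}
and Lemma \ref{lemm:capacity} gives, uniformly in $t$,
\begin{equation}\label{L1}
\|t^{-1}u(\cdot,t)-P\|_{L^1(\cN)}=o(1).
\end{equation}
By Lemma \ref{lemm:barriers}(ii), the distance from $\Sigma_t$ to $\Gamma$ is bounded below independently of $\rho$.

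For a bounded set $E\subset\R^3$ we denote its Newtonian potential by
\[
\cG_E(X)=\int_E\frac{dY}{4\pi|X-Y|},\qquad\text{so that}\quad\Delta\cG_E=-\chi_E .
\]

\medskip
\textbf{Step 3: The lifespan is finite.} Since $P(Y_1)<P(Y_2)$, we can fix $\tau>0$ with
\[
\tau P(Y_1)<\tfrac12<\tau P(Y_2).
\]
We claim that $T^*\le T:=\tau\Lambda$. Suppose not, and let $E=(\Omega_T\setminus D_T)\cap\cN$.

By \eqref{eq:u}, the function $h=u(\cdot,T)+\cG_E$ is harmonic in $\cN$. By \eqref{well}, $\|\cG_E\|_{L^1(\cN)}=O(\rho^2)=o(T)$. Hence \eqref{L1} shows that $h/T\to P$ locally uniformly in $\cN$.

Consider a solid cylinder of radius $\rho+O(\rho^2)$ and of fixed length. At points within $2\rho$ of its axis and at a fixed distance from its ends, its potential equals $(\frac12+o(1))\Lambda$. The set $E$ is contained in such a cylinder. Therefore, on the disk $\{|x-x_*|\le2\rho,\ y=y_2\}$,
\[
u(\cdot,T)\ge\big(\tau P(Y_2)-\tfrac12-o(1)\big)\Lambda>0 .
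\]
So this disk lies in $\Omega_T$.

Now fix $0<\eta'<\min\{\eta,y_2-y_1\}$ and consider the cylinder
\[
Q=\{|x-x_*|<\rho-\rho^2,\ |y-y_1|<\eta'\},
\]
which is disjoint from $D_T$. If $Q\subset\Omega_T$, then $Q\subset E$ and
\[
u(Y_1,T)\le\big(\tau P(Y_1)-\tfrac12+o(1)\big)\Lambda<0,
\]
which is impossible. So $Q$ contains a point of $\cO\setminus\Omega_T$.

This point lies inside the cylinder $\{|x-x_*|<2\rho,\ y_0-\eta<y<y_2\}$. The side and the lower face of this cylinder lie in $D_T\subset\Omega_T$, and its upper face is the disk above. Thus $\cO\setminus\Omega_T$ is disconnected, and $\Omega_T$ is not admissible. This proves the claim. In particular $T^*<\eps$ for small $\rho$.

\medskip
\textbf{Step 4: The free boundary turns over.} By Proposition \ref{prop:cont}, $u(\cdot,T^*)$ has a singular point. Let $X^*$ be any such point. By (W2), Lemma \ref{lemm:small} applies at scale $\rho$. Together with \eqref{upper} it gives
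\begin{equation}\label{lower}
\eps_1\rho^2\le\sup_{B_\rho(X^*)}u(\cdot,T^*)\le CT^*\big(\mathsf d(X^*)+\rho\big).
\end{equation}
In particular $T^*\ge c\rho^2$, so the solution is classical at the time $t_1=\rho^{5/2}$.

Suppose that $N_y\ge0$ on $\Sigma_{t_1}$. Then $\chi_{\Omega_{t_1}}$ is nonincreasing in $y$ in $\cO$. On $B=B_\eta(Y_1)$ consider
\[
w=u(\cdot+(y_2-y_1)e,t_1)-u(\cdot,t_1).
\]
By \eqref{eq:u} and \eqref{well}, $\Delta w\le\chi_S$, where $S=B\cap\{\,|\,|x-x_*|-\rho\,|\le\rho^2\}$. So $w+\cG_S$ is superharmonic in $B$, and $\cG_S=O(\rho^3\log(1/\rho))=o(t_1)$. By the mean value inequality and \eqref{L1},
\[
w(Y_1)\ge t_1\big(P(Y_2)-P(Y_1)-o(1)\big)>0 .
\]
Hence $u(Y_2,t_1)>0$. The ball $B_{\rho/2}(Y_2)$ is disjoint from $D_{t_1}$, so nondegeneracy gives $\sup u(\cdot,t_1)\ge\rho^2/24$. This contradicts \eqref{upper}. Therefore $N_y<0$ somewhere on $\Sigma_{t_1}$.

\medskip
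\textbf{Step 5: All singular points are necks.} We claim that, uniformly over the singular points $X^*$ of $u(\cdot,T^*)$,
\begin{equation}\label{neck}
q_{X^*}\longrightarrow\tfrac14|x|^2\quad\text{as }\rho\to0 .
\end{equation}
Take any sequence of radii $\rho\to0$, of data in $\cU_\rho$ and of singular points. It suffices to prove \eqref{neck} along a subsequence.

Since $T^*\le\tau\Lambda$, \eqref{lower} gives $\mathsf d(X^*)\ge3R$, where $R=c/\log(1/\rho)\gg\rho$. Since $X^*\notin D_{T^*}$, it follows that $X^*$ lies in the well. Moreover, the set $E=(\Omega_{T^*}\setminus D_{T^*})\cap B_R(X^*)$ is contained in $\{|x-x_*|\le2\rho\}$. The function $h=u(\cdot,T^*)+\cG_E$ is harmonic in $B_R(X^*)$, and $0\le h\le C\Lambda$. Therefore
\begin{equation}\label{gradh}
|\na h|\le C\Lambda/R=o(\rho)\quad\text{in }B_{R/2}(X^*).
\end{equation}

Let $X'$ be the point of the axis at the height of $X^*$. For $Z=(z,\zeta)\in\R^2\times\R$ set
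\[
U_\rho(Z)=\rho^{-2}u(X'+\rho Z,T^*).
\]
The rescaled set $E$ lies in the cylinder $\mathcal C=\{|z|\le2\}$, and
\begin{equation}\label{kernel}
\int_{\mathcal C}\frac{dY}{|Z-Y|^2}\le\frac C{1+|z|}.
\end{equation}
By \eqref{gradh} and \eqref{kernel}, the functions $U_\rho$ are uniformly Lipschitz. They vanish at the rescaled singular points, which stay bounded. Along a subsequence these points converge to some $Z^*$, and $U_\rho\to U$ in $C^1_{\rm loc}(\R^3)$. The limit is Lipschitz and satisfies
\[
U\ge0,\qquad U(Z^*)=0,\qquad\Delta U=\chi_{\{U>0\}\setminus\Omega_\infty}.
\]
Here $\Omega_\infty$ is the set of points at distance greater than $1$ from either the axis $\{z=0\}$ or an upward ray of it. By \eqref{lower}, $U\not\equiv0$.

Let $\Theta$ be a vertical translation or a reflection in a vertical plane. It moves the points $Y\in\mathcal C$ by a bounded amount, so
\[
\Big|\frac1{|\Theta Z-Y|}-\frac1{|Z-Y|}\Big|\le C_\Theta\Big(\frac1{|\Theta Z-Y|^2}+\frac1{|Z-Y|^2}\Big).
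\]
With \eqref{gradh} and \eqref{kernel} this yields
\begin{equation}\label{decay}
|U\circ\Theta-U|\le\frac{C_\Theta}{1+|z|}.
\end{equation}
We will use the following consequence of the Phragm\'en--Lindel\"of principle in the cylinders $\{|z|<r\}$.
\begin{itemize}
\item[(PL)] A nonnegative subharmonic function on $\R^3$ with polynomial growth, which tends to zero as $|z|\to\infty$ uniformly in $\zeta$, is identically zero.
\end{itemize}

By (PL), $U$ does not vanish identically in $\Omega_\infty$. It is harmonic and nonnegative there, hence positive. Since $\na U=0$ at the zeros of $U$, Hopf's lemma gives $U>0$ on $\p\Omega_\infty$ as well. Thus $Z^*\notin\overline{\Omega_\infty}$. By Theorem \ref{theo:obstacle}(iii), $Z^*$ is a singular point of $U$, and $q_{X^*}\to q_{Z^*}$.

On the set $\{U\circ\Theta>U\}$ we have $U\circ\Theta>0$, and hence
\[
\Delta(U\circ\Theta-U)\ge\chi_{\Omega_\infty}-\chi_{\Omega_\infty}\circ\Theta .
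\]
If $\Theta$ is an upward translation, the right-hand side is nonnegative. By \eqref{decay} and (PL), applied to $(U\circ\Theta-U)_+$, we get $\p_\zeta U\le0$.

If $\Theta$ is the reflection in a plane $\{\xi\cdot z=a\}$ with $|\xi|=1$ and $a\ge0$, the right-hand side is nonnegative in the half-space $\{\xi\cdot z>a\}$. We apply (PL) to $(U\circ\Theta-U)_+$ in this half-space, extended by zero, and get $U\circ\Theta\le U$ there. Taking $a=0$ shows that $U$ is axisymmetric. Taking $a>0$ shows that $\p_\xi U\ge0$ wherever $\xi\cdot z>0$.

If $Z^*$ were off the axis, $U$ would thus be monotone in an open cone of directions near $Z^*$, contrary to \eqref{cone}. So $Z^*$ is on the axis. Then $q_{Z^*}$ is axisymmetric and independent of $\zeta$, and therefore equals $\frac14|z|^2$. This proves \eqref{neck}.

\medskip
\textbf{Step 6: Blow-up of the curvature and the velocity.} Fix $\rho$ small and a singular point $X^*$. By \eqref{neck}, the zero set of $q_{X^*}$ is contained in a line.

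Suppose that $\max_{\Sigma_t}|\mathrm{II}|$ stays bounded along a sequence $t_k\uparrow T^*$. There are points $X_k\in\Sigma_{t_k}$ converging to $X^*$. Each of them lies on a piece of $\Sigma_{t_k}$ that is a graph over a disk of fixed size, with a uniform $C^2$ bound. In the limit, $u(\cdot,T^*)$ vanishes on a $C^{1,1}$ surface through $X^*$. Then $q_{X^*}$ vanishes on a plane, which is a contradiction.

Suppose next that $\|v(t_k)\|_{L^\infty}$ stays bounded. A subsequence of $p(\cdot,t_k)$ then converges to a Lipschitz function $p^*\ge0$ with $p^*(X^*)=0$. This function is harmonic in the connected set $\Omega_{T^*}$ and satisfies $\p_\nu p^*=-\nu_y$ on $\Gamma$. So it is positive in $\Omega_{T^*}$.

Let $\mathcal K$ be a thin open double cone around a line containing the zero set of $q_{X^*}$. For small $r$, the set $X^*+(\overline{B_r}\setminus\mathcal K)$ lies in $\Omega_{T^*}\cup\{X^*\}$. If $\mathcal K$ is thin enough, its complement carries a positive harmonic function, vanishing on $\p\mathcal K$, which is homogeneous of some degree $\alpha<1$. By comparison, $p^*\ge c|X-X^*|^\alpha$ along a ray from $X^*$. This contradicts the Lipschitz bound.

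We have proved \eqref{blowup}, and the proof of Theorem \ref{theo:main} is complete. \qed

\appendix

\section{Proof of Lemma \ref{lemm:small}}\label{app:small}

Suppose that $u_k$ and $D_k$ satisfy the assumptions and that $\sup_{B_1}u_k\to0$. Fix a small absolute constant $\eps_0\in(0,\frac16)$. Let $r_k$ be the largest $r\le1$ such that $\sup_{B_r}u_k\ge\eps_0r^2$. It exists by nondegeneracy, and $r_k\to0$. Equality holds at $r=r_k$, so by nondegeneracy again $B_{r_k}$ meets $D_k$.

Along a subsequence, $r_k^{-1}D_k$ converges to a half-space, and $r_k^{-2}u_k(r_k\,\cdot)$ converges in $C^1_{\rm loc}$ to a function $U\not\equiv0$. We choose coordinates $(x',x_3)$ in which the half-space is $\{x_3<0\}$. Then
\[
U\ge0,\qquad\Delta U=\chi_{\{U>0\}\cap\{x_3>0\}},\qquad\sup_{B_R}U\le2\eps_0R^2\ \text{ for large }R .
\]
By nondegeneracy, $U$ vanishes on a cone
\begin{equation}\label{appcone}
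\{x_3\ge R_0+C\sqrt{\eps_0}\,|x'|\},
\end{equation}
where $C$ is an absolute constant.

\textbf{Step 1: Linear growth.} Let $w=(U(x',x_3)-U(x',-x_3))_+$ for $x_3>0$, and $w=0$ otherwise. This function is subharmonic and grows at most quadratically. By \eqref{appcone}, its support fills a fraction at most $C\sqrt{\eps_0}$ of every large ball $B_R$. If $\eps_0$ is small, the mean value inequality gives $\sup_{B_R}w\le\frac18\sup_{B_{2R}}w$ for large $R$. Hence $w=0$.

In the lower half-space $U$ is harmonic and nonnegative. By the Herglotz representation, its integral over $B_R\cap\{x_3<0\}$ is $O(R^4)$. Since $w=0$, the same holds for its integral over $B_R$. As $U$ is subharmonic, $\sup_{B_R}U\le CR$ for large $R$. The gradient estimate on balls of radius $\sqrt R$ then gives $\sup_{B_R}|\na U|\le C\sqrt R$.

\textbf{Step 2: The limit is one-dimensional.} For a horizontal vector $a$, the function $|U(\cdot+a)-U|$ is subharmonic and is $O(R^{1/2})$ on $B_R$. It vanishes on a cone of the form \eqref{appcone}. If $\eps_0$ is small, the complement of this cone is contained in a slightly wider cone that carries a positive homogeneous harmonic function of degree greater than $\frac12$. By the Phragm\'en--Lindel\"of principle, $U(\cdot+a)=U$.

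Thus $U$ depends only on $x_3$, and it vanishes for large $x_3$. Since $U\not\equiv0$, there is $V>0$ such that $U=\frac12(V-x_3)_+^2$ for $x_3\ge0$, and $U>0$ for $x_3<0$. The limit of the singular points is a zero of $U$, so it lies in $\{x_3>0\}$. By Theorem \ref{theo:obstacle}(iii) it is a singular point of $U$. But $U$ has no singular points. \qed

\section{A singular solution in two dimensions}

We prove Proposition \ref{prop:2D}. For small $\eps$ choose smooth functions with
\begin{align*}
&-2\le b\le0,&& b=-2\ \text{ for }|x|\le\eps,&& b=0\ \text{ for }|x|\ge2\eps,\\
&-1\le f_0\le1,&& f_0=-1\ \text{ for }|x|\le\eps/2,&& f_0=1\ \text{ for }|x|\ge\eps .
\end{align*}
Then $f_0>b$. Suppose that $T^*>T:=A\eps$, where $A$ is a large absolute constant chosen below and $\eps$ is small in terms of $A$.

For $t\le T$, the domain $\Omega_t\supset D_t$ contains the rectangle $(2\eps,1+2\eps)\times(0,\frac34)$, on whose lower side $\p_yp=-1$. We compare $p$ with the harmonic function that has the same Neumann data and vanishes on the other three sides. By Hopf's lemma, $p(3\eps,y,t)\ge c\eps$ for $\frac14\le y\le\frac12$. Hence
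\[
u(3\eps,\tfrac13,T)\ge cA\eps^2 .
\]
Since $u\ge0$ and $|\Delta u|\le1$, Harnack's inequality gives $u\le C\eps^2$ within distance $4\eps$ of any zero of $u$ at height $\frac13$. So for large $A$ the segment $\{|x|\le\eps,\ y=\frac13\}$ lies in $\Omega_T$. The rest of the line $\{y=\frac13\}$ lies in $D_T$. Thus the whole line lies in $\Omega_T$.

The volume of $\Omega_t$ is conserved, $\Omega_t\subset\{y\le1\}$, and $\frac d{dt}\int_{\Omega_t}y=-\int_{\Omega_t}|v|^2$. Therefore
\[
\int_0^T\!\!\int_{\Omega_t}|v|^2=\int_{\Omega_T}(1-y)-\int_{\Omega_0}(1-y)\le\int_{\{f_0<y<1\}}(1-y)\le4\eps .
\]
Let $\psi=\max\{-y,0\}$. The trench $\cO\cap\{y<0\}$ has area at most $8\eps$, so
\[
\int_{\Omega_T}\psi-\int_{\Omega_0}\psi=\int_0^T\!\!\int_{\Omega_t}v\cdot\na\psi\le(8\eps T)^{1/2}(4\eps)^{1/2}=O(\eps^{3/2}).
\]
Filling the trench would increase this integral by at least $\eps/2$. Hence the trench contains a point of $\cO\setminus\Omega_T$. The line $\{y=\frac13\}$ separates this point from infinity, so $\Omega_T$ is not admissible. We conclude that $T^*\le A\eps$. \qed

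\end{document}
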